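\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qle}{\sim_{\mathbb{Q}}}
\newcommand{\orb}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

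\title[Pluricanonical maps away from rational curves]{Uniform very ampleness of pluricanonical systems away from rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using an orbifold form of subadjunction and a theorem of Birkar, we bound from below the volume of log canonical centres which are not covered by rational curves of small degree. We deduce that for every $n$ there is an integer $r_n$ such that, if $X$ is a smooth projective $n$-fold of general type and $r\geq r_n$, then the $r$-canonical map is an embedding at every point which does not lie on a rational curve. At every point of the canonical model we determine the least very ample multiple of the canonical divisor, up to a factor depending only on $n$. We also prove a version in arbitrary Kodaira dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of general type and dimension $n$. Hacon and M\textsuperscript{c}Kernan \cite{HM06}, Takayama \cite{Tak06} and Tsuji \cite{Tsu06} proved that the pluricanonical map $\phi_{rK_X}$ is birational once $r$ exceeds a constant depending only on $n$. This describes $\phi_{rK_X}$ at a general point. One would like to know at which points a pluricanonical map of bounded degree is defined, and at which points it is an embedding.

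For curves and surfaces the answer is classical, as $5K$ is very ample on the canonical model. From dimension three on, the Cartier index of the canonical model is unbounded. The effective results at a prescribed point, such as \cite{Kol93}, \cite{AS95}, \cite{Fuj10} and \cite{Han26}, concern Cartier divisors, so at best they give a bound proportional to this index. The extensions of \cite{HM06} to log pairs \cite{HMX14}, to Weil divisors \cite{Bir23} and to arbitrary Kodaira dimension \cite{OAI26a}, \cite{HLS26} do not depend on the index, but they again concern the general point. It is known that the locus where no pluricanonical map is an embedding is covered by rational curves \cite{Tak08}, \cite{BBP13}, but this gives no bound on $r$. Xu asked when a pluricanonical system of bounded degree has no fixed part, and Liu and Xie \cite{LX22} answered this for surfaces.

We say that a divisor is \textbf{very ample on} an open set $U$ if it is Cartier on $U$ and its global sections generate it on $U$ and embed $U$ in projective space. It is \textbf{very ample at} $x$ if it is very ample on a neighbourhood of $x$. We prove:

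\begin{theorem}\label{t_main}
For every positive integer $n$ there is an integer $r_n$ with the following property. Every smooth projective variety $X$ of general type and dimension $n$ has an open subset $U$, containing every point which does not lie on a rational curve, such that $rK_X$ is very ample on $U$ for all $r\geq r_n$.
\end{theorem}

A very general point lies on no rational curve, so \eqref{t_main} contains the main theorem of \cite{HM06}. On the canonical model we can treat every point, and the answer is optimal up to the constant. Let $X$ be a projective log canonical variety with $K_X$ ample. For $x\in X$, let $i(x)$ be the Cartier index of $K_X$ at $x$, and let $\mu(x)$ be the least degree $K_X\cdot C$ of a rational curve $C$ through $x$, with $\mu(x)=\infty$ if there is none. Put
$$
\rho(x)=\max\{i(x),\,1/\mu(x)\}.
$$

\begin{theorem}\label{t_point}
We may choose $r_n$ so that the following holds for every projective log canonical variety $X$ of dimension $n$ with $K_X$ ample, every $x\in X$ and every positive integer $r$.
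\begin{enumerate}
\item If $rK_X$ is very ample at $x$, then $i(x)$ divides $r$ and $r\geq\rho(x)$.
\item If $i(x)$ divides $r$ and $r\geq r_n\rho(x)$, then $rK_X$ is very ample at $x$.
\end{enumerate}
\end{theorem}

Thus the singularities away from $x$ matter only through the rational curves of small degree passing through $x$. Such curves do occur, even through smooth points of terminal threefolds, see \eqref{e_short}. Both theorems follow from \eqref{t_pair}, a result on ample $\Q$-divisors on arbitrary log pairs. Here are two consequences of \eqref{t_point}.

\begin{corollary}\label{c_volume}
With $X$ and $x$ as in \eqref{t_point}, every subvariety $V$ of dimension $d$ through $x$ satisfies
$$
K_X^d\cdot V\geq\frac{\mult_xV}{\big((r_n+1)\rho(x)\big)^d}.
$$
In particular, if $K_X$ is Cartier at $x$ and some curve of degree $\delta<1/(r_n+1)$ passes through $x$, then so does a rational curve of degree at most $(r_n+1)\delta$.
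\end{corollary}

\begin{corollary}\label{c_fixed}
Let $X$ be the canonical model of a smooth projective $n$-fold of general type, and let $r\geq r_n$. Every prime divisor on $X$ which is a fixed component of $|rK_X|$, or is contracted by $\phi_{rK_X}$, is covered by rational curves of degree less than $r_n/r$.
\end{corollary}

The hypothesis that $X$ is of general type can also be removed. One must then allow for multiple fibres of the Iitaka fibration, as elliptic surfaces already show.

\begin{theorem}\label{t_iitaka}
We may choose $r_n$ so that the following holds. Let $X$ be a smooth projective variety of dimension $n$, and let $x\in X$ lie on no rational curve. Then some pluricanonical form of positive degree does not vanish at $x$. Let $i(x)$ be the greatest common divisor of the degrees of such forms.

If $i(x)$ divides $r$ and $r\geq r_ni(x)$, then $x$ is not a base point of $|rK_X|$, and near $x$ the map $\phi_{rK_X}$ is the composite of the Iitaka map
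$$
X\dashrightarrow Z=\Proj\bigoplus_{m\geq0}H^0(X,mK_X)
$$
with an embedding of an open subset of $Z$. If the Iitaka map is smooth at $x$, then $i(x)$ divides an integer depending only on $n$.
\end{theorem}

At a very general point, \eqref{t_iitaka} is the effective Iitaka fibration conjecture of \cite{HM06}, recently proved in \cite{OAI26a} and \cite{HLS26}. Its proof uses the results from recent preprints which are stated in \eqref{t_recent}. Statements \eqref{t_main}--\eqref{c_fixed} do not depend on them.

We now sketch the proof of \eqref{t_main}. We work on the canonical model. As in \cite{AS95} and \cite{HM06}, we look for a divisor $\Gamma\qle tK_X$, with $t$ bounded, which has $x$ as a log canonical centre. To cut down a centre $V$ through $x$, we need a lower bound for the volume of $N=K_X|_V$. If $x$ is very general, then $V$ is of general type and one uses induction. At a special point $V$ need not be of general type, and $N$ is a $\Q$-divisor with unbounded denominators.

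Two observations deal with this. First, subadjunction accounts for the denominators: if $N$ has denominator $q_P$ along the prime divisor $P$, then
$$
(t+1)N-K_V-\sum_P(1-1/q_P)P
$$
is $\Q$-linearly equivalent to an effective divisor. Secondly, if $V$ is not covered by rational curves of degree less than one, then the integral divisor $2K+\lceil kN\rceil$ is big on a resolution of $V$, for a bounded $k$. A theorem of Birkar \cite{Bir23} bounds its volume from below, and the first observation bounds it from above by a multiple of the volume of $N$. This separates points, and Castelnuovo--Mumford regularity then gives an embedding.

The closest earlier work is \cite{Bir23}, where the denominators of a Weil divisor are controlled on the general member of a covering family of centres. Birkar's theorem contains that of \cite{HM06}, so we do not obtain a new proof of the latter. The method of \S\ref{s_cut} is that of Angehrn and Siu, in the form given to it by Koll\'ar \cite{Kol97} and Fujino \cite{Fuj10}.

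Our constant $r_n$ is not explicit. By \cite{ETW23} it grows at least doubly exponentially. We have also not been able to answer the following form of Xu's question in every dimension.

\begin{question}\label{q_codim}
Can $r_n$ be chosen so that, on every canonical model $X$ of dimension $n$, the divisor $rK_X$ is very ample outside a closed subset of codimension at least two for all $r\geq r_n$?
\end{question}

By \eqref{t_point} and \eqref{t_pair}, this is equivalent to a uniform positive lower bound for the degree of rational curves which cover a divisor of $X$. The analogue for kawamata log terminal surfaces is false \cite{LX22}.

\section{Preliminaries}

\subsection{Notation and conventions}

We work over $\C$. Points are closed and rational curves are complete. Divisors have rational coefficients unless they are called integral. For a divisor $D$ on a normal variety, $H^0(D)$ is the space of rational functions $\psi$ with $\ddiv\psi+D\geq0$. We call $D$ \textbf{$\Q$-effective} if it is $\Q$-linearly equivalent to an effective divisor; it need not be $\Q$-Cartier. We say that $D$ is Cartier at $x$ if it is integral and Cartier near $x$. If $q_P$ is the denominator of the coefficient of $P$ in $D$, we put
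$$
\orb{D}=\sum_P\Big(1-\frac1{q_P}\Big)P.
$$
This does not change when an integral divisor is added to $D$. For every integer $k$, the fractional part of $kD$ satisfies $\{kD\}\leq\orb{kD}\leq\orb{D}$.

A \textbf{log pair} $(X,\Delta)$ consists of a normal variety and a divisor $\Delta\geq0$ with $K_X+\Delta$ $\Q$-Cartier. We use the terms lc, klt, dlt and $\epsilon$-lc as in \cite{Kol13} and \cite{Bir23}. An \textbf{lc centre} is either $X$ itself, or the image of a divisor of log discrepancy zero, provided the pair is lc at the generic point of this image. An \textbf{snc boundary} is a divisor with simple normal crossings support and coefficients in $[0,1]$.

A \textbf{contraction} is a projective morphism $h\colon X\to Z$ of normal varieties with $h_*\OO_X=\OO_Z$. If $N$ is $\Q$-Cartier on $Z$, then $H^0(h^*N)=H^0(N)$. Hence an effective divisor which is $\Q$-linearly equivalent to $h^*N$ is the pullback of an effective divisor $\Q$-linearly equivalent to $N$.

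\subsection{Volumes}

\begin{theorem}[{\cite[Theorem 1.1]{Bir23}}]\label{t_birkar}
Given $d$ and $\epsilon>0$, there is an integer $b$ with the following property. If $Y$ is a projective $\epsilon$-lc variety of dimension $d$, and $G$ is a nef and big integral divisor with $G-K_Y$ pseudo-effective, then $|bG|$ defines a birational map. In particular $\vol(G)\geq b^{-d}$.
\end{theorem}

\begin{lemma}\label{l_volume}
Given $d$ and $0<\epsilon<1$, there is $w(d,\epsilon)>0$ with the following property. Let $Y$ be a smooth projective variety of dimension $d$, let $B$ be an snc boundary with coefficients at most $1-\epsilon$, and let $M$ be a nef and big divisor. If $G$ is a big integral divisor with $G\qle e(K_Y+B+M)$ for some $e\geq1$, then $\vol(G)\geq w(d,\epsilon)$.
\end{lemma}
\begin{proof}
The pair $(Y,B)$ is $\epsilon$-lc. We may write $M\qle A+\eta E$ with $E\geq0$ fixed, $A$ ample and $\eta>0$ as small as we wish. So there is $\Theta\geq0$ with $\Theta\qle B+M$ and $(Y,\Theta)$ $\frac\epsilon2$-lc. By \cite{BCHM10} this pair has a $\Q$-factorial minimal model $(Y',\Theta')$, and $Y'$ is $\frac\epsilon2$-lc. The pushforward $G'$ of $G$ is integral, nef and big, and has the same volume as $G$. Moreover $G'-K_{Y'}\qle(1-\frac1e)G'+\Theta'$ is pseudo-effective. Now apply \eqref{t_birkar}.
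\end{proof}

\subsection{Rational curves}\label{ss_rat}

Let $L$ be an ample divisor on a projective variety $X$. The degrees $L\cdot C$ form a discrete set, and rational curves specialise to unions of rational curves \cite[II.2]{Kol96}. Thus, for every $c$, the union of the rational curves with $L\cdot C<c$ is closed.

We write $\Rat(X)$ for the union of all rational curves on $X$. It is a countable union of closed subsets. If a subvariety $T$ is not contained in $\Rat(X)$, then $T$ is not uniruled, and a very general point of $T$ is not in $\Rat(X)$.

\begin{lemma}\label{l_pseff}
Let $L$ be an ample divisor on a projective variety $V$ of dimension $d$. Suppose that some point of $V$ lies on no rational curve $C$ with $L\cdot C<1$. If $N$ is the pullback of $L$ to a resolution $Y$, then $K_Y+2dN$ is pseudo-effective.
\end{lemma}
\begin{proof}
If not, then by \cite{BDPP13} there is a covering family of curves $C'$ with $-K_Y\cdot C'>2dN\cdot C'$. By the theorem of Miyaoka and Mori \cite[II.5.8]{Kol96}, through every point of $C'$ there is a rational curve $C$ with
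$$
N\cdot C\leq2d\,\frac{N\cdot C'}{-K_Y\cdot C'}<1.
$$
So the rational curves of degree less than one cover a dense subset of $V$. Their union is closed, a contradiction.
\end{proof}

\begin{lemma}\label{l_mmp}
Let $(Y,\Theta)$ be a klt pair and let $y\notin\Rat(Y)$.
\begin{enumerate}
\item If $g\colon Y\to Z$ is a contraction and $-(K_Y+\Theta)$ is $g$-nef, then $g$ is equidimensional near $y$. If $g$ is also birational, it is an isomorphism near $y$.
\item Any sequence $Y\dashrightarrow Y'$ of $(K_Y+\Theta)$-flips and divisorial contractions is an isomorphism near $y$, and the image of $y$ is not in $\Rat(Y')$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Theorems 1 and 2]{Kaw91}, the locus where the fibres of $g$ have dimension greater than $\dim Y-\dim Z$ is covered by rational curves. With Zariski's main theorem this gives (1). Applying (1) to each extremal contraction in turn gives (2).
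\end{proof}

\subsection{Log canonical centres}\label{ss_cbf}

We recall the canonical bundle formula. Let $f\colon T\to W$ be a contraction of projective varieties, and let $\Theta$ be a divisor on $T$ such that
\begin{equation}\tag{$*$}\label{e_pres}
K_T+\Theta+\tfrac1m\ddiv\psi=f^*D
\end{equation}
for a rational function $\psi$ and a $\Q$-Cartier divisor $D$. Assume that, over the generic point of $W$, $\Theta$ is effective and $(T,\Theta)$ is klt. For a prime divisor $P$ on $W$, let $c_P$ be the lc threshold of $f^*P$ with respect to $(T,\Theta)$ over the generic point of $P$. The \textbf{discriminant} is $B=\sum(1-c_P)P$, and the \textbf{moduli part} is $M=D-K_W-B$. If $\Theta\geq0$, then $B\geq0$.

Both divisors are defined in the same way on higher birational models of $W$. On all sufficiently high models, $M$ is nef, $\Q$-effective and compatible with pullback \cite[Theorem 3.3]{Amb05}.

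The following is a weak form of subadjunction, compare \cite{Kaw98} and \cite{FH23}.

\begin{lemma}\label{l_sub}
Let $T$ be the normalisation of a positive-dimensional lc centre of a projective log pair $(X,\Gamma)$. Then $(K_X+\Gamma)|_T-K_T$ is $\Q$-effective.
\end{lemma}
\begin{proof}
We may assume that the centre is not $X$. Take a dlt modification \cite[\S2]{FH23}. This is a $\Q$-factorial crepant model $(X',\Gamma')$, with $\Gamma'\geq0$, which becomes dlt when the coefficients greater than one are lowered to one. Let $S$ be minimal among the strata of this dlt pair which map onto the given centre. By adjunction, the pullback of $K_X+\Gamma$ to $S$ is $K_S+\Gamma_S$, where $\Gamma_S\geq0$ and $(S,\Gamma_S)$ is klt over the generic point of $T$.

Let $S\to T'\to T$ be the Stein factorisation. By the canonical bundle formula, $(K_X+\Gamma)|_{T'}-K_{T'}$ is $\Q$-effective. Add the ramification divisor of $T'\to T$ and push forward to $T$.
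\end{proof}

\subsection{Vanishing}

We use the following theorem of Ambro and Fujino.

\begin{theorem}[{\cite[Theorem 6.3]{Fuj11}}]\label{t_van}
Let $g\colon Y\to Z$ be a morphism of projective varieties, with $Y$ smooth. Let $\Lambda$ be an integral divisor with $\Lambda\qle K_Y+B+g^*H$, where $B$ is an snc boundary and $H$ is ample. Then $H^j(Z,g_*\OO_Y(\Lambda))=0$ for all $j>0$.
\end{theorem}

\subsection{Varieties which are not uniruled}

The next theorem is needed only for \eqref{t_iitaka}.

\begin{theorem}\label{t_recent}
Fix a positive integer $n$.
\begin{enumerate}
\item A smooth projective variety which is not uniruled has a good minimal model.
\item There is a positive integer $m_n$ such that $H^0(m_nK_Y)\neq0$ for every smooth projective variety $Y$ of dimension at most $n$ which is not uniruled.
\item For every $m$ there is a positive integer $p=p(n,m)$ such that, in the situation of \eqref{e_pres} with $\dim T\leq n$, the divisor $pM$ is Cartier on all sufficiently high models of $W$.
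\end{enumerate}
\end{theorem}

By \cite{BDPP13}, a smooth projective variety is not uniruled if and only if its canonical divisor is pseudo-effective. Part (1) is due to OpenAI and to Hu, Ji and Liu, see \cite[\S1]{HLS26}. Parts (2) and (3) are contained in \cite[Theorems 1.1 and 1.6]{HLS26}, which follow the work in \cite{OAI26a} and \cite{OAI26b}.

\section{Lifting sections}\label{s_lift}

In \S\S\ref{s_lift}--\ref{s_volumes} we use the following notation:
\begin{enumerate}
\item $h\colon X\to Z$ is a contraction of projective varieties, with $\dim X\leq n$ and $\dim Z>0$;
\item $L$ is an ample divisor on $Z$;
\item $(X,\Delta)$ is a log pair with $\Delta\geq\orb{h^*L}$;
\item $K_X+\Delta\qle h^*J$ for a $\Q$-Cartier divisor $J$ on $Z$.
\end{enumerate}
For \eqref{t_main} and \eqref{t_point}, $h$ will be the identity.

We say that $\Gamma$ has \textbf{cost} $t$ if $\Gamma=\Delta+h^*D$, where $D\geq0$ is $\Q$-Cartier and $tL-J-D$ is ample. It then also has cost $t'$ for every $t'\geq t$. We say that $\Gamma$ is \textbf{lc over} $z\in Z$ if $(X,\Gamma)$ is lc near $h^{-1}(z)$.

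A \textbf{centre} of $\Gamma$ is either $Z$, or the image in $Z$ of a divisor of log discrepancy at most zero for $(X,\Gamma)$. A centre remains a centre when $\Gamma$ is increased. Where $\Gamma$ is lc, an intersection of centres is a union of centres \cite[\S4.4]{Kol13}. So if $\Gamma$ is lc over $z$, there is a unique \textbf{minimal centre} through $z$.

\begin{lemma}\label{l_adjoint}
Let $k$ be a positive integer and let $\Gamma$ have cost $k$. Let $U\subset Z$ be an open set on which $kL$ is Cartier and over which $\Gamma$ is lc. Let $\pi\colon Y\to X$ be a log resolution of $\Gamma$ and $h^*L$, put $g=h\circ\pi$, and write $K_Y+\Gamma_Y=\pi^*(K_X+\Gamma)$. Let $S$ be the sum of the components of $\Gamma_Y$ of coefficient one which meet $g^{-1}(U)$, and put
$$
\Lambda=\lceil kg^*L-\Gamma_Y\rceil+S.
$$
\begin{enumerate}
\item $\pi_*\Lambda\leq kh^*L$, so that $H^0(\Lambda)\subset H^0(kL)$.
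\item Over $U$, the divisor $\Lambda-kg^*L$ is effective and $\pi$-exceptional, and has no component in $S$. In particular $g_*\OO_Y(\Lambda)|_U=\OO_U(kL)$.
\item $\Lambda\qle K_Y+B+g^*H$, where $B\geq S$ is an snc boundary and $H$ is ample.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $U$ the divisor $kg^*L$ is integral and the coefficients of $\Gamma_Y$ are at most one. As $\Gamma\geq0$, this gives (2). It also gives (1) along the components of $\pi_*S$. Along the other prime divisors of $X$, (1) holds because $\Gamma\geq\orb{h^*L}\geq\{kh^*L\}$. For (3), take $B=\{\Gamma_Y-kg^*L\}+S$ and $H=kL-J-D$.
\end{proof}

\begin{lemma}\label{l_lift}
Let $k$ be a positive integer and let $\Gamma$ have cost $k$. Suppose that $kL$ is Cartier at $z$, that $\Gamma$ is lc over $z$, and that $\{z\}$ is a centre. Then some section of $kL$ does not vanish at $z$. If $kL$ is Cartier at $y$, and $y$ lies on a centre which does not contain $z$, then this section may be chosen to vanish at $y$.
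\end{lemma}
\begin{proof}
We apply \eqref{l_adjoint} to a small neighbourhood $U$ of $z$. Choose $Y$ so that some component $E_0$ of $S$ maps to $z$. By (2), there is an exact sequence
$$
0\longrightarrow g_*\OO_Y(\Lambda-E_0)\longrightarrow g_*\OO_Y(\Lambda)\longrightarrow\C_z\longrightarrow0,
$$
where the last map is evaluation at $z$. By (3) and \eqref{t_van}, applied with the boundary $B-E_0$, the first sheaf has no $H^1$. So there is $\sigma\in H^0(\Lambda)\subset H^0(kL)$ which does not vanish at $z$.

Given $y$, we may also assume that $\Gamma_Y$ has a component $E$ of coefficient at least one with $y\in g(E)$ and $g(E)\cap U=\emptyset$. Then $kg^*L$ is integral along $E$, and $E$ is not in $S$. So the coefficient of $E$ in $\Lambda-kg^*L$ is negative. Thus $\sigma$, as a section of $kL$, vanishes on $g(E)$ near $y$.
\end{proof}

The next proposition is a local version of the usual passage from freeness to very ampleness, compare \cite[\S1.8]{Laz04}.

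\begin{proposition}\label{p_ample}
Let $U\subset Z$ be an open set over which $\Delta$ is lc. Let $a$ and $k$ be positive integers such that $aL$ and $kL$ are Cartier on $U$ and $kL-J$ is ample. Suppose that $H^0(aL)$ generates $\OO_U(aL)$, and that the resulting morphism from $U$ to projective space is quasi-finite. Then $(k+(n+2)a)L$ is very ample on $U$.
\end{proposition}
\begin{proof}
We may assume that $U\neq\emptyset$. Let $Z'$ be the normalisation in $\C(Z)$ of the closure of the image of $U$, and let $A$ be the pullback of $\OO(1)$ to $Z'$. Then $A$ is ample and globally generated. By Zariski's main theorem, $U\to Z'$ is an open immersion.

Apply \eqref{l_adjoint} to $\Gamma=\Delta$, choosing $Y$ so that $g'\colon Y\to Z'$ is a morphism. The open subset $g^{-1}(U)$ of $g'^{-1}(U)$ is proper over $U$, so these two sets are equal. The elements of $H^0(aL)$ generate a sheaf $\OO_Y(M)\simeq g'^*A$, where $M\leq ag^*L$, with equality over $U$. Put
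$$
\FF(j)=g'_*\OO_Y(\Lambda+jM)\simeq g'_*\OO_Y(\Lambda)\otimes A^{\otimes j}.
$$
For $j\geq0$, this is a torsion-free sheaf on $Z'$ with
$$
\FF(j)|_U=\OO_U((k+ja)L)\qquad\text{and}\qquad H^0(\FF(j))\subset H^0((k+ja)L).
$$
The divisor $g^*H$ in (3) of \eqref{l_adjoint} is semiample, so $B+g^*H$ is $\Q$-linearly equivalent to an snc boundary. By \eqref{t_van}, $\FF(j)$ has no higher cohomology for $j\geq1$.

Thus $\FF(n+1)$ and $\FF(n+2)$ are $0$-regular with respect to $A$, and so they are globally generated \cite[Theorem 1.8.5]{Laz04}. Let $z\in U$. The sequences
$$
0\longrightarrow\mm_z\FF(j)\longrightarrow\FF(j)\longrightarrow\C_z\longrightarrow0
$$
give $H^1(\mm_z\FF(n+1))=0$, and $H^l(\mm_z\FF(j))=0$ for $l\geq2$ and $j\geq1$. So $\mm_z\FF(n+2)$ is also $0$-regular, and hence globally generated.

Let $Z''\to Z'$ be the closure of the graph of the map $\phi$ given by $H^0(\FF(n+2))$. It is an isomorphism over $U$. By the previous paragraph, the scheme-theoretic fibre of $\phi\colon Z''\to\PP^N$ over $\phi(z)$ is the reduced point $z$. As $\phi$ is proper, it is a closed immersion over a neighbourhood of $\phi(z)$. This holds for every $z\in U$, so $\phi$ embeds $U$. The same is then true of the map given by the larger space $H^0((k+(n+2)a)L)$.
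\end{proof}

\section{Cutting down log canonical centres}\label{s_cut}

\begin{definition}\label{d_large}
Let $v$ be a positive function on the positive integers. We write $Z(v)$ for the set of points $z\in Z$ such that
\begin{enumerate}
\item $L$ is Cartier at $z$ and $\Delta$ is lc over $z$, and
\item whenever $\Gamma$ has integral cost $t>0$, is lc over $z$, and has minimal centre $V$ through $z$ of dimension $d>0$, we have $L^d\cdot V\geq v(t)$.
\end{enumerate}
\end{definition}

In this section we prove:

\begin{proposition}\label{p_separate}
Suppose that $L-J$ is nef. There is a positive integer $a$, depending only on $n$ and $v$, such that $H^0(aL)$ generates $aL$ at every point of $Z(v)$ and separates any two points of $Z(v)$.
\end{proposition}

\begin{lemma}\label{l_cut}
Let $\Gamma=\Delta+h^*D$ be lc over $z$, and let $V$ be a centre through $z$ of dimension $d>0$. If $H$ is an ample divisor on $Z$ with $H^d\cdot V>d^d$, then there is an effective divisor $D'\qle H$, whose support does not contain $V$, such that $\Gamma+h^*D'$ is not lc over $z$.
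\end{lemma}
\begin{proof}
Take a log resolution $Y$ of $(X,\Gamma)$, with $g$ and $\Gamma_Y$ as in \eqref{l_adjoint}. If $V=Z$, put $E=Y$. Otherwise we may choose a component $E$ of $\Gamma_Y$ of coefficient one with $g(E)=V$. Let $V^\circ\subset V$ be a smooth dense open set over which $E\to V$ is smooth, and over which no component of a fibre of $E\to V$ lies in a component of $\Gamma_Y$ other than $E$.

Suppose that $u\in V^\circ$, and that $D'\geq0$ is a $\Q$-Cartier divisor, not containing $V$, with $\mult_u(D'|_V)>d$. Let $F$ be a component of the fibre of $E$ over $u$. Then $F$ has codimension $d$ in $E$, and $g^*D'|_E$ has multiplicity greater than $d$ along $F$. So $(E,g^*D'|_E)$ is not lc at the generic point of $F$. By adjunction, $\Gamma+h^*D'$ is not lc over $u$.

We now let $u$ tend to $z$. Choose $k$ so large and divisible that $H^0(Z,kH)\to H^0(V,kH|_V)$ is onto and $h^0(V,kH|_V)>\binom{kd+d}{d}$. Fix a subspace $R\subset H^0(Z,kH)$ which maps isomorphically onto $H^0(V,kH|_V)$. Choose a smooth pointed curve $(C,0)$ and a morphism $\beta\colon C\to V$ with $\beta(0)=z$, whose image meets $V^\circ$.

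For general $c\in C$, the elements of $R$ whose restrictions to $V$ vanish to order greater than $kd$ at $\beta(c)$ form a non-zero subspace. Choosing a line in it over the generic point of $C$, we get a rational map $c\mapsto[\sigma_c]$ to the projective space of lines in $R$. This extends to a morphism on $C$. Let $D_c$ be $\frac1k$ times the divisor of zeros of $\sigma_c$, and let $\mathcal D$ be the corresponding divisor on $Z\times C$. No $D_c$ contains $V$, and for general $c$ the divisor $\Gamma+h^*D_c$ is not lc over $\beta(c)$.

Suppose that $\Gamma+h^*D_0$ were lc over $z$. By inversion of adjunction \cite{Kaw07}, the pair
$$
\big(X\times C,\ X\times\{0\}+\Gamma\times C+(h\times1)^*\mathcal D\big)
$$
would be lc near $h^{-1}(z)\times\{0\}$, and so over a neighbourhood of $(z,0)$. Restricting to a general fibre, $\Gamma+h^*D_c$ would be lc over $\beta(c)$, a contradiction. So we may take $D'=D_0$.
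\end{proof}

\begin{proof}[Proof of \eqref{p_separate}]
For each $t$, choose a positive integer $\lambda(t)$ with $\lambda(t)^dv(t)>d^d$ for $1\leq d\leq n$. Put
$$
t_0=2,\qquad t_{j+1}=t_j+\lambda(t_j),\qquad a=t_{2n}.
$$
Note that $\Delta$ has cost $t_0$.

Here is the basic step. Let $\Sigma\subset Z(v)$ consist of one or two points. Suppose that $\Gamma$ has cost $t_j$, is lc over each point of $\Sigma$, and has the same minimal centre $V$ through each of them, with $\dim V>0$. Apply \eqref{l_cut} at one point of $\Sigma$, with $H=\lambda(t_j)L$. Let $c<1$ be the largest number such that $\Gamma'=\Gamma+ch^*D'$ is lc over each point of $\Sigma$. Then $\Gamma'$ has cost $t_{j+1}$. Some point of $\Sigma$ lies on a centre of $\Gamma'$ which is contained in $\Supp D'$. The minimal centre through that point lies in $V\cap\Supp D'$, so it is strictly smaller than $V$.

Let $z\in Z(v)$. Starting from $\Delta$, at most $n$ steps with $\Sigma=\{z\}$ make $\{z\}$ a centre. By \eqref{l_lift}, $aL$ is generated at $z$.

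Now let $y\neq z$ be points of $Z(v)$. Starting from $\Delta$, apply the basic step with $\Sigma=\{y,z\}$ for as long as the minimal centres through $y$ and $z$ coincide. After at most $n$ steps they differ. By minimality, they cannot both contain both points. So, exchanging $y$ and $z$ if necessary, $y$ lies on a centre which does not contain $z$. At most $n$ further steps with $\Sigma=\{z\}$ make $\{z\}$ a centre. By \eqref{l_lift}, some section of $aL$ vanishes at $y$ but not at $z$.
\end{proof}

\section{Volumes of log canonical centres}\label{s_volumes}

We now find points of $Z(v)$, for a function $v$ which depends only on $n$. We start with the orbifold form of subadjunction. If $L$ is Cartier at a point of a subvariety $V\subset Z$, we may add a principal divisor to $L$ so that $V\not\subset\Supp L$. We do this without comment. The pullback of $L$ to a normal variety dominating $V$ is then an actual divisor.

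\begin{lemma}\label{l_orb}
Let $\Gamma$ have cost $t$, and let $T$ be the normalisation of an lc centre of $(X,\Gamma)$. Suppose that the image $V$ of $T$ in $Z$ has positive dimension, and that $L$ is Cartier at some point of $V$. If $N$ is the pullback of $L$ to $T$, then
$$
tN-K_T-\orb{N}
$$
is $\Q$-effective.
\end{lemma}
\begin{proof}
As $tL-J-D$ is ample, it suffices to show that
$$
\Xi=(K_X+\Gamma)|_T-K_T-\orb N
$$
is $\Q$-effective. Choose $k$ such that $kL$ is very ample, and let $H$ be the pullback to $X$ of a general member of $|kL|$. Write $H=kh^*L+\ddiv\varphi$. Then $\varphi$ is a unit at the generic point of the lc centre. By Bertini's theorem, $H$ is reduced and has no component in common with $h^*L$, and $H|_T$ is reduced and has no component in common with $N$.

Let $\pi\colon X'\to X$ be the normalisation of $X$ in $\C(X)(\varphi^{1/k})$. The ramification index over a prime divisor $P$ is $k/\gcd(k,\ord_P\varphi)$. This is $k$ if $P$ is a component of $H$, and otherwise it is the denominator of $h^*L$ along $P$. Hence $\Gamma'=\pi^*(\Gamma-\orb{h^*L})$ is effective, and
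$$
K_{X'}+\Gamma'=\pi^*\Big(K_X+\Gamma+\big(1-\tfrac1k\big)H\Big).
$$
Since $\pi$ is \'etale over the generic point of the given lc centre, this centre is the image of an lc centre of $(X',\Gamma')$. Let $T'$ be the normalisation of the latter, and let $\tau\colon T'\to T$ be the induced finite morphism.

The function $\varphi|_T$ has divisor $H|_T-kN$, and it has a $k$th root on $T'$. So every ramification index of $\tau$ over a component of $H|_T$ is divisible by $k$. Over any other prime divisor, it is divisible by the denominator of $N$. By the Hurwitz formula,
$$
K_{T'}-\tau^*\Big(K_T+\orb N+\big(1-\tfrac1k\big)H|_T\Big)\geq0.
$$
On the other hand, $(K_{X'}+\Gamma')|_{T'}-K_{T'}$ is $\Q$-effective by \eqref{l_sub}. When we add these two divisors, the terms involving $H$ cancel and we obtain $\tau^*\Xi$. Now push forward to $T$.
\end{proof}

\begin{proposition}\label{p_short}
There is a function $v$, depending only on $n$, with the following property. Suppose that $h$ is the identity, that $(X,\Delta)$ is lc at $x$, that $L$ is Cartier at $x$, and that $x$ lies on no rational curve $C$ with $L\cdot C<1$. Then $x\in Z(v)$.
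\end{proposition}
\begin{proof}
Let $\Gamma$, $t$, $V$ and $d$ be as in \eqref{d_large}. Let $W$ be the normalisation of $V$ and put $N=L|_W$. Let $Y\to W$ be a log resolution of $N$, and let $N_Y$ be the pullback of $N$. Put $k=4d+1$, $F=\lceil kN_Y\rceil-kN_Y$ and
$$
G=2K_Y+\lceil kN_Y\rceil=2\Big(K_Y+\frac12F+\frac k2N_Y\Big).
$$
By \eqref{l_pseff}, the integral divisor $G$ is big. So $\vol(G)\geq w(d,\frac12)$, by \eqref{l_volume}.

The pushforward of $G$ to $W$ is at most $2(K_W+\orb N)+kN$. By \eqref{l_orb}, it follows that $h^0(lG)\leq h^0(l(2t+k)N)$ for all sufficiently divisible $l$. Therefore
$$
L^d\cdot V\geq\frac{w(d,\frac12)}{(2t+4d+1)^d}.
$$
Let $v(t)$ be the minimum of the right hand side over $1\leq d\leq n$.
\end{proof}

The rest of this section is needed only for \eqref{t_iitaka}. There $Z$ may be covered by rational curves, and we have to use their absence on $X$ instead.

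\begin{lemma}\label{l_contain}
Suppose that $X$ is $\Q$-factorial and klt, and that $\Delta=0$. Let $D\geq0$ be a $\Q$-Cartier divisor such that $\Gamma=h^*D$ is lc over $z$, and let $x\in h^{-1}(z)\setminus\Rat(X)$. Let $T$ be an lc centre of $(X,\Gamma)$ which meets $h^{-1}(z)$. Then
\begin{enumerate}
\item $x\in T$, and
\item the general fibre of $T\to h(T)$ is irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $x\notin T$. Then $T\neq X$, so $h(T)\subset\Supp D$. Replace $Z$ by an affine neighbourhood of $z$ over which $\Gamma$ is lc. Let $E$ be a divisor of log discrepancy zero with centre $T$. For small $\eta>0$, the pair $(X,(1-\eta)\Gamma)$ is klt, and $E$ has log discrepancy $1-e<1$ with respect to it.

By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Q$-factorial model $X'\to X$ whose only exceptional divisor is $E$; if $E$ is a divisor on $X$, take $X'=X$. As $X$ is $\Q$-factorial, $X'\to X$ is an isomorphism outside $T$. So we may regard $x$ as a point of $X'$, which lies neither in $E$ nor in $\Rat(X')$. Let $K_{X'}+\Theta+eE$ be the pullback of $K_X+(1-\eta)\Gamma$. Then $(X',\Theta)$ is klt, and $K_{X'}+\Theta\qle-eE$ over $Z$.

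Over $Z\setminus h(T)$, this pair is its own good minimal model. By \cite[Theorem 1.1 and Corollary 2.9]{HX13}, a klt pair with a good minimal model over a dense open subset of the base has one over the whole base, and it is reached by a minimal model program. By \eqref{l_mmp}, this program is an isomorphism near $x$. Hence, for some $l>0$, there is a section of $\OO_{X'}(-lE)$ which does not vanish at $x$. But such a section is a regular function on $Z$ which vanishes on $h(T)$, and so at $z$. This contradiction proves (1).

We return to the original $Z$. Put $V=h(T)$ and $d=\dim V$. Let $H_1,\dots,H_d$ be very general hyperplane sections of $Z$, and let $y\in V\cap H_1\cap\dots\cap H_d$. By Bertini's theorem, $\Gamma+\sum h^*H_j$ is lc over $y$, and every irreducible component of $T\cap h^{-1}(y)$ is one of its lc centres. By (1), $T\not\subset\Rat(X)$. As $y$ is a very general point of $V$, none of these components is contained in $\Rat(X)$. Applying (1) over $y$, we see that each component contains a very general point of every other. So there is only one component.
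\end{proof}

\begin{proposition}\label{p_fibred}
There is a function $v$, depending only on $n$, with the following property. Suppose that $X$ is $\Q$-factorial and klt, and that $\Delta=0$. If $x\notin\Rat(X)$ and $L$ is Cartier at $z=h(x)$, then $z\in Z(v)$.
\end{proposition}
\begin{proof}
Let $\Gamma$, $t$, $V$ and $d$ be as in \eqref{d_large}. Let $T$ be the normalisation of an lc centre of $(X,\Gamma)$ which maps onto $V$. Let $W$ be the normalisation of $V$ and put $N=L|_W$. By \eqref{l_contain}, $T$ is not uniruled, and the induced morphism $f\colon T\to W$ is a contraction.

Put $m=m_n$ and $p=p(n,m)$, as in \eqref{t_recent}. Choose a non-zero regular $m$-canonical form on a resolution of $T$, and let $\Omega\geq0$ be $\frac1m$ times its divisor on $T$. Then $\Omega\qle K_T$. By \eqref{l_orb}, there is an effective divisor $E\qle tN$ on $W$ with
\begin{equation}\tag{$**$}\label{e_E}
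f^*E\geq\Omega+\orb{f^*N}.
\end{equation}
In particular $\Omega$ does not dominate $W$.

By construction $m(K_T-\Omega)\sim0$, and all log discrepancies of $(T,-\Omega)$ are at least one. So \eqref{e_pres} holds with $\Theta=-\Omega$ and $D=0$. On a sufficiently high resolution $Y\to W$ we get
$$
K_Y+B+M=0,
$$
where $M$ is nef, $pM$ is Cartier, and the coefficients of $B$ are less than one. Then $pB$ is integral, so these coefficients are at most $1-1/p$. We may assume that $\Supp B\cup\Supp N_Y$ has simple normal crossings, where $N_Y$ is the pullback of $N$.

Let $B=B^+-B^-$ be the decomposition into positive and negative parts. Put $k=(2p)!$, $F=\lceil kN_Y\rceil-kN_Y$ and
$$
G=2pB^-+\lceil kN_Y\rceil=2p\Big(K_Y+B^++\frac1{2p}F+M+\frac k{2p}N_Y\Big).
$$
Then $G$ is integral and big, so $\vol(G)\geq w(d,\frac1{2p})$ by \eqref{l_volume}.

It remains to bound the pushforward of $G$ to $W$. Let $P$ be a prime divisor on $W$, and let $Q$ be a prime divisor on $T$ which dominates $P$. Let $e$ be the multiplicity of $Q$ in $f^*P$, over the generic point of $P$. Let $\omega$ and $\theta$ be the coefficients of $Q$ in $\Omega$ and $\orb{f^*N}$, and let $\epsilon$ be the coefficient of $P$ in $E$. By \eqref{e_E} and the definition of $c_P$,
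$$
e\epsilon\geq\omega+\theta\qquad\text{and}\qquad\frac1p\leq c_P\leq\frac{1+\omega}e.
$$
So the coefficient of $P$ in $B^-$, which is $\max\{0,c_P-1\}$, is at most $\omega/e\leq\epsilon$.

Suppose that $P$ is a component of $F$. Then the denominator of $N$ along $P$ is greater than $2p$. If $e\geq2p$, then
$$
\epsilon\geq\frac\omega e\geq\frac1p-\frac1e\geq\frac1{2p}.
$$
If $e<2p$, then $f^*N$ is not integral along $Q$, so that $\theta\geq\frac12$ and $\epsilon\geq\frac1{4p}$. In both cases the coefficient of $P$ in $F$ is at most $4p\epsilon$.

Thus the pushforward of $G$ is at most $6pE+kN\qle(6pt+k)N$, and
$$
L^d\cdot V\geq\frac{w(d,\frac1{2p})}{(6pt+k)^d}.
$$
Again we take the minimum over $1\leq d\leq n$.
\end{proof}

\section{Proof of \eqref{t_main}}\label{s_proof}

We first prove the general statement for log pairs. The hypothesis $\Delta\geq\orb L$ below holds if $L$ is integral. It also holds if $L=K_X+\Delta$ and the coefficients of $\Delta$ are $1$ or of the form $1-1/q$.

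\begin{theorem}\label{t_pair}
For every positive integer $n$ there is an integer $c_n$ with the following property. Let $(X,\Delta)$ be a projective log pair of dimension $n$, and let $L$ be an ample $\Q$-divisor with $\Delta\geq\orb L$. Let $s$ and $r\geq c_ns$ be positive integers such that $sL-(K_X+\Delta)$ is nef. Let $U$ be the set of points $x$ such that
\begin{enumerate}
\item $(X,\Delta)$ is lc at $x$,
\item $sL$ and $rL$ are Cartier at $x$, and
\item $L\cdot C\geq1/s$ for every rational curve $C$ through $x$.
\end{enumerate}
Then $U$ is open and $rL$ is very ample on $U$.
\end{theorem}
\begin{proof}
The set $U$ is open by \S\ref{ss_rat}. Let $h$ be the identity and put $J=K_X+\Delta$. Apply \eqref{p_short} and \eqref{p_separate} with $sL$ in place of $L$. We find an integer $a$, depending only on $n$, such that $H^0(asL)$ generates $\OO_U(asL)$ and separates the points of $U$.

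Put $c_n=(n+2)a+2$ and $k=r-(n+2)as$. Then $k\geq2s$, so $kL-J$ is ample, and $kL$ is Cartier on $U$. The result follows from \eqref{p_ample}, with $as$ in place of $a$.
\end{proof}

In what follows we take $r_n\geq2c_n$.

\begin{proof}[Proof of \eqref{t_main}]
By \cite{BCHM10}, a minimal model program for $X$ ends with a minimal model, which has a crepant birational contraction to the canonical model $Z$. Let $X^\circ$ be the largest open set on which $X\dashrightarrow Z$ is an open immersion. By \eqref{l_mmp}, every $x\notin\Rat(X)$ lies in $X^\circ$. Its image is then a smooth point of $Z$ which lies on no rational curve.

Let $U\subset X^\circ$ be the set of points whose images lie on no rational curve $C$ with $K_Z\cdot C<1$. Since $H^0(rK_X)=H^0(rK_Z)$, the result follows from \eqref{t_pair}, applied to $Z$ with $\Delta=0$, $L=K_Z$ and $s=1$.
\end{proof}

\begin{proof}[Proof of \eqref{t_point}]
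Suppose that $rK_X$ is very ample at $x$. Then it is Cartier at $x$, so $i(x)$ divides $r$. If $C$ is a curve through $x$, some member of $|rK_X|$ passes through $x$ and does not contain $C$. This member is $\Q$-Cartier, and Cartier at $x$, so
\begin{equation}\tag{$\dagger$}\label{e_sesh}
rK_X\cdot C\geq\mult_xC\geq1.
\end{equation}
This proves (1).

For (2), let $s$ be the least positive multiple of $i(x)$ with $s\geq1/\mu(x)$. Then $s\leq2\rho(x)$, so $r\geq c_ns$. Apply \eqref{t_pair} with $\Delta=0$ and $L=K_X$.
\end{proof}

\begin{proof}[Proof of \eqref{c_volume}]
By \eqref{t_point}, $rK_X$ is very ample at $x$ for some $r\leq(r_n+1)\rho(x)$. By \eqref{e_sesh}, the Seshadri constant of $K_X$ at $x$ is at least $1/r$. The inequality now follows from \cite[Proposition 5.1.9]{Laz04}. The last statement is the case $d=1$.
\end{proof}

\begin{proof}[Proof of \eqref{c_fixed}]
A general point $x$ of the divisor is a smooth point of $X$ at which $rK_X$ is not very ample. By \eqref{t_point}, $\mu(x)<r_n/r$. The union of the rational curves of degree less than $r_n/r$ is closed, and it is not $X$, as $X$ is not uniruled. So the divisor is one of its irreducible components, and it contains those curves which pass through its general point.
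\end{proof}

\begin{proof}[Proof of \eqref{t_iitaka}]
The variety $X$ is not uniruled. By \eqref{t_recent} and \cite[Corollary 2.9]{HX13}, a minimal model program leads to a good minimal model. By \eqref{l_mmp}, we may replace $X$ by this model. Thus $X$ is $\Q$-factorial and terminal, $x\notin\Rat(X)$ is a smooth point, and the Iitaka map is a contraction $h\colon X\to Z$ with $K_X\qle h^*J$ and $J$ ample. In particular some pluricanonical form does not vanish at $x$. Put $z=h(x)$ and $i=i(x)$.

The divisor of any non-zero pluricanonical form is the pullback of an effective $\Q$-Cartier divisor on $Z$. If the form does not vanish at $x$, then this divisor does not contain $z$. Taking a Laurent monomial in such forms, we find a $\Q$-Cartier divisor $L$ on $Z$ such that $z\notin\Supp L$, $h^*L$ is integral and $h^*L\sim iK_X$.

If $Z$ is a point, then $iK_X\sim0$ and $i$ divides $m_n$, so we are done. Otherwise we are in the situation of \S\ref{s_lift}, with $\Delta=0$ and $L-J$ nef. Let $v$ be as in \eqref{p_fibred} and let $a$ be as in \eqref{p_separate}. Then $z\in Z(v)$, so $H^0(aL)$ generates $aL$ near $z$.

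Let $C\subset Z$ be a curve through $z$. By \eqref{l_mmp}, $h$ is equidimensional near $x$. As $Z$ is normal, $h$ is universally open near $x$ \cite[14.4.4]{EGA}. So some component of $h^{-1}(C)$ through $x$ dominates $C$. A very general point of this component is not in $\Rat(X)$. By \eqref{p_fibred}, a very general point $y\in C$ belongs to $Z(v)$, and so $H^0(aL)$ separates $y$ and $z$.

Thus the map given by $H^0(aL)$ contracts no curve through $z$, and it is quasi-finite near $z$. By \eqref{p_ample}, $kL$ is very ample at $z$ for all $k\geq(n+2)a+2$. Since $H^0(kL)=H^0(kiK_X)$, the first assertion holds once $r_n\geq(n+2)a+2$.

Finally, suppose that $h$ is smooth at $x$. Then $Z$ is smooth at $z$. Let $h^*G$ be the divisor of a non-zero $m_n$-canonical form. Every prime divisor through $z$ has reduced pullback near $x$. So $G$ is integral near $z$, and hence Cartier at $z$. As $G$ is ample, $kG$ is generated at $z$ for all large $k$. Therefore $i$ divides $m_n$.
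\end{proof}

We end by showing that the term $1/\mu(x)$ in \eqref{t_point} cannot be omitted.

\begin{example}\label{e_short}
Fix $k\geq2$. Let $\C^*$ act on $\C^4$ with weights $(1,k,-1,-k-1)$, and let $Y$ be the quotient of $(\C^2\setminus\{0\})\times\C^2$. Its only singular point is terminal, of type $\frac1k(1,-1,-1)$. We have $K_Y=\OO(1)$, so the zero section $C=\PP(1,k)\simeq\PP^1$ satisfies $K_Y\cdot C=1/k$.

The morphism from $Y$ to the affine quotient contracts $C$ and nothing else. Choose a projective compactification of the affine quotient which is smooth away from the image of $C$, and let $\overline Y$ be the corresponding compactification of $Y$. Let $H$ be the pullback to $\overline Y$ of a sufficiently ample divisor, so that $K_{\overline Y}+H$ is ample. Let $X\to\overline Y$ be the double cover branched along a general member of $|2H|$.

Then $X$ is a terminal threefold with $K_X$ ample. The cover is \'etale near $C$, so $X$ contains a rational curve of degree $1/k$. At a general point $x$ of this curve we have $i(x)=1$, but by \eqref{e_sesh} $rK_X$ is not very ample at $x$ for any $r<k$. In particular the codimension in \eqref{q_codim} cannot be increased.
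\end{example}

\end{document}
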